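\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Tor}{\mathrm{Tor}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Mt}{\widetilde{M}}
\newcommand{\htop}{h_{\mathrm{top}}}
\swapnumbers
\newtheorem{thm}{\sc Theorem}[section]
\newtheorem{cor}[thm]{\sc Corollary}
\newtheorem{lem}[thm]{\sc Lemma}
\newtheorem{prop}[thm]{\sc Proposition}
\newtheorem{rem}[thm]{\sc Remark}

\title{The Pontrjagin product and manifolds of zero entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the conjecture of Paternain and Petean that the universal cover of a closed manifold with a smooth metric of zero topological entropy has the rational homotopy type of a finite elliptic complex. We also prove the same statement for Reeb flows on spherizations, and exponential lower bounds for the number of geodesics in a fixed homotopy class on complete manifolds. The proofs combine the additivity of the action under the Pontrjagin product with a growth theorem for Hopf algebras which need not be of finite type.
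\end{abstract}

\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{\numberline{}Introduction}

Let $M$ be a closed connected manifold with a $C^\infty$ Riemannian metric, and let $N_T(x,y)$ be the number of geodesics from $x$ to $y$ of length at most $T$. By a theorem of Y.\ Yomdin \cite{yom87}, the topological entropy of the geodesic flow satisfies
\begin{equation}\label{entropy}
\htop \geq \limsup_{T\to+\infty} \frac{1}{T}\log \int_M N_T(x,y)\,dy, \qquad \forall x\in M,
\end{equation}
see \cite[Chapter 3]{pat99}. For almost every $y$, Morse theory bounds $N_T(x,y)$ from below by the homology of a sublevel of the energy on the space of paths. Hence the topology of $M$ may prevent the entropy from vanishing.

Two obstructions of this kind are classical. The first is due to E.\ Dinaburg \cite{din71}: if $\htop=0$, then $\pi_1(M)$ has subexponential growth. The second concerns finite fundamental groups. A simply connected space is {\em rationally elliptic} if its rational homology and its rational homotopy both have finite total dimension; such a space has the rational homotopy type of a finite complex. Y.\ F\'elix, S.\ Halperin and J.-C.\ Thomas \cite{fht82} showed that the ranks of the homotopy groups of a finite simply connected complex which is not elliptic grow exponentially. M.\ Gromov \cite{gro78} showed that on a closed simply connected manifold each class of degree $j$ in the homology of the loop space is carried by loops of length $O(j)$. It follows that a closed simply connected manifold with $\htop=0$ is rationally elliptic (see \cite[Chapter 5]{pat99}).

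When $\pi_1(M)$ is infinite, the universal cover $\Mt$ is not compact and its homology may be infinite dimensional, so neither of the last two results applies to it. G.\ Paternain and J.\ Petean \cite{pp06} proved that in dimensions four and five $\htop=0$ still forces $\Mt$ to be rationally elliptic, and they conjectured that this holds in every dimension. L.\ Macarini and F.\ Schlenk \cite{ms11} extended the loop space method from geodesic flows to all Reeb flows on the spherization of $T^*M$. U.\ Frauenfelder and F.\ Schlenk \cite{fs14} considered manifolds for which $\pi_1(M)$ has polynomial growth and $\Mt$ is not homotopy equivalent to a finite complex. They obtained a lower bound of order $e^{\sqrt{T}}$ for the number of geodesics in each homotopy class, which is too weak to yield positive entropy. To our knowledge, the conjecture has remained open in dimension six and higher.

Our main result confirms it, with no assumption on the dimension or on the fundamental group.

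\bigskip

\noindent{\sc Theorem A.} {\em Let $M$ be a closed connected manifold. Assume that $M$ has a $C^\infty$ Riemannian metric of zero topological entropy or, more generally, that some $C^\infty$ Reeb flow on the spherization of $T^*M$ has zero topological entropy. Then $\Mt$ is rationally elliptic. Moreover, $H_*(\Mt;\K)$ is finite dimensional for every field $\K$.}

\bigskip

As a consequence, such a manifold has $\chi(M)\geq 0$, and if $\pi_1(M)$ is infinite its Euler characteristic and its signature vanish (Corollary \ref{euler}). The estimate behind Theorem A does not use compactness, and it holds in each homotopy class separately.

\bigskip

\noindent{\sc Theorem B.} {\em Let $M$ be a complete connected Riemannian manifold. Assume that $\Mt$ is not rationally elliptic, or that $H_*(\Mt;\K)$ is infinite dimensional for some field $\K$. Then there is $h>0$ with the following property. For every pair of non-conjugate points $x,y$ and every homotopy class of paths from $x$ to $y$, this class contains at least $e^{hT}$ geodesics of length at most $T$, for all large $T$.}

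\bigskip

Thus the bound $e^{\sqrt T}$ of \cite{fs14} becomes exponential, for every fundamental group, as soon as some field detects that the homology of $\Mt$ is infinitely generated. We make no claim about the case in which the integral homology of an elliptic $\Mt$ is infinitely generated but no field detects this.

Our argument has a point in common with the work of A.\ Abbondandolo and M.\ Schwarz \cite{as10}. They identify the triangle product on the Floer homology of a cotangent fiber with the Pontrjagin product, and they set up both products in such a way that concatenation adds actions with no error term. Therefore, a product of $m$ classes taken from a fixed finite set is carried by chords of action $O(m)$. We only need the Morse theoretical half of this statement, which is elementary (Lemma \ref{additive}; see also \cite{gh09}). The passage to Reeb flows is provided by \cite{ms11}, which rests on the isomorphism of \cite{as06}. The use of the growth of this algebra as a source of entropy is due to M.\ Alves and M.\ Meiwes \cite{am19}. In this way, Theorems A and B are reduced to the following purely topological statement.

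\bigskip

\noindent{\sc Theorem C.} {\em Let $\K$ be a field and let $Y$ be a simply connected space such that $H_i(Y;\K)=0$ for all large $i$. Assume that $H_*(Y;\K)$ is infinite dimensional, or that $\K=\Q$ and $\pi_*(Y)\otimes\Q$ is infinite dimensional. Then the Pontrjagin algebra $H_*(\Omega Y;\K)$ contains a finitely generated subalgebra of exponential growth.}

\bigskip

The new case is the first one, in which $Y$ is not of finite type. For Lie algebras of finite type, closely related growth results can be found in \cite{fht09}.

Section \ref{pontr} introduces the action filtration and recalls its relationship with geodesics and entropy. In Section \ref{proofs} we state a theorem about Hopf algebras and we deduce Theorems A, B and C from it. That theorem is proved in Section \ref{hopf}. Appendix \ref{appendix} contains the facts about bar constructions that we use. We end this introduction with the two ideas of Section \ref{hopf}.

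\paragraph{One cycle instead of a finite model.} The classes of large degree produced by rational homotopy theory involve Whitehead products of higher order. These depend on null-homotopies, whose size in $\Mt$ we cannot control. We use only ordinary products. The fact that the homology of $Y$ vanishes in high degrees implies that its Pontrjagin algebra $U$ has {\em finite depth}, that is $\Tor^U(\K,U^\vee)\neq 0$. In the finite type case this is a weak form of the depth theorem of \cite{fhjlt88,fhlt89}. A non-zero class in this group is represented by a cycle $z$ which involves finitely many elements of $U$. These generate a Hopf subalgebra $E$, and we keep $z$ and $E$ fixed throughout the proof.

\paragraph{Commutators with a fixed cycle.} Take $N$ primitive elements of degree $j$ which are independent modulo $E$. We show that their iterated commutators with $z$, taken in increasing order, are linearly independent. Otherwise $z$ would be a boundary. This produces $cN^r$ primitive elements in a degree close to $rj$, for some $r\geq 2$. The constant $c$ and the error in the degree depend only on $z$, so the step can be repeated indefinitely without leaving a finitely generated subalgebra. The shape of this iteration comes from \cite{fht82}, and the idea of letting a quotient act on the homology of its kernel comes from \cite{fhjlt88}.

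\numberwithin{equation}{section}

\section{The Pontrjagin product and the action}\label{pontr}

\subsection{Notation}

We work over a field $\K$, with homological gradings and the Koszul sign rule. In particular, $[x,a]=xa-(-1)^{|x||a|}ax$. Graded vector spaces are not assumed to be of finite type. The graded dual $V^\vee$ of $V$ is defined by $(V^\vee)_{-i}=\Hom(V_i,\K)$.

If $U$ is a connected graded Hopf algebra, $\overline U$ denotes the elements of positive degree and
\[
\overline\Delta:\overline U\to\overline U\otimes\overline U,\qquad \overline\Delta a=\Delta a-a\otimes 1-1\otimes a,
\]
is the reduced coproduct. Its kernel in degree $j$ is the space $P_j(U)$ of {\em primitive} elements. We view $U^\vee$ as a left $U$-module, by dualizing right multiplication.

Let $G$ be a connected graded algebra which is generated by a finite dimensional graded subspace $V\subset \overline G$, and set
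\[
\gamma_V(m):=\dim(\K+V+\dots+V^m).
\]
We say that $G$ has {\em exponential growth} if there is $\alpha>0$ such that $\gamma_V(m)\geq e^{\alpha m}$ for every $m$. This property does not depend on $V$.

\begin{lem}\label{fekete}
If $\alpha>0$ and $\dim G_j\geq e^{\alpha j}$ for infinitely many $j$, then $G$ has exponential growth.
\end{lem}

\begin{proof}
The function $\gamma_V$ is submultiplicative, so $\gamma_V(m)^{1/m}$ converges to its infimum. Since $\dim G_j\leq\gamma_V(j)$, this infimum is at least $e^\alpha$.
\end{proof}

\subsection{The action filtration}

Let $M$ be a complete connected Riemannian manifold and let $q_0\in M$. Denote by $\Omega$ the space of loops $\gamma:[0,1]\to M$ of class $W^{1,2}$ based at $q_0$, and set
\[
\mathbb{S}(\gamma):=\int_0^1|\gamma'(t)|^2\,dt,\qquad \Omega^T:=\{\gamma\in\Omega\mid \mathbb{S}(\gamma)\leq T^2\}.
\]
Let $\Omega_0$ be the component of contractible loops. Lifting loops identifies it with the loop space of $\Mt$. Concatenation and the diagonal make
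\[
U:=H_*(\Omega_0;\K)=H_*(\Omega\Mt;\K)
\]
a connected graded Hopf algebra. Let $U^T\subset U$ be the image of $H_*(\Omega_0\cap\Omega^T;\K)$. These subspaces increase with $T$. Their union is $U$, because $\mathbb S$ is bounded on compact sets.

\begin{lem}\label{additive}
For all $S,T>0$ we have $U^S\cdot U^T\subset U^{S+T}$.
\end{lem}

\begin{proof}
For $0<s<1$, let $\gamma_1*_s\gamma_2$ be the concatenation which runs through $\gamma_1$ on $[0,s]$ and through $\gamma_2$ on $[s,1]$. The maps $*_s$ are all homotopic, and
\[
\mathbb S(\gamma_1*_s\gamma_2)=\frac{\mathbb S(\gamma_1)}{s}+\frac{\mathbb S(\gamma_2)}{1-s}.
\]
For $s=S/(S+T)$, the map $*_s$ sends $\Omega^S\times\Omega^T$ into $\Omega^{S+T}$.
\end{proof}

\begin{prop}\label{level}
Assume that $U$ contains a finitely generated graded subalgebra of exponential growth. Then there is $h_0>0$ such that $\dim U^T\geq e^{h_0T}$ for all large $T$.
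\end{prop}

\begin{proof}
A finite dimensional generating space $V$ of the subalgebra is contained in $U^\lambda$ for some $\lambda>0$. By Lemma \ref{additive}, $\K+V+\dots+V^m\subset U^{m\lambda}$. Hence $\dim U^T\geq e^{\alpha\lfloor T/\lambda\rfloor}$ for $T\geq\lambda$.
\end{proof}

\subsection{Geodesics and Reeb flows}

Let $x,y\in M$ be non-conjugate. Every homotopy class of paths from $x$ to $y$ contains a path $\omega_1*\omega_2$, where $\omega_1$ goes from $x$ to $q_0$, $\omega_2$ goes from $q_0$ to $y$, and both have constant positive speed. Let $\ell$ be the sum of their lengths.

\begin{lem}\label{morse}
For every $T>0$, the class of $\omega_1*\omega_2$ contains at least $\dim U^T$ geodesics of length at most $T+\ell$.
\end{lem}

\begin{proof}
The map $\gamma\mapsto\omega_1*\gamma*\omega_2$ is a homotopy equivalence from $\Omega_0$ to the corresponding component of the path space. If we choose the concatenation times as in Lemma \ref{additive}, it sends $\Omega_0\cap \Omega^T$ into $\{\mathbb S\leq(T+\ell)^2\}$. A slightly larger sublevel of this component has the homotopy type of a finite complex with one cell for each geodesic of length at most $T+\ell$ in the class \cite[\S\S 16--17]{mil63}. So the number of these cells is at least $\dim U^T$.
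\end{proof}

A {\em Reeb flow on the spherization of $T^*M$} is the Reeb flow of the Liouville form on a smooth hypersurface of $T^*M$ which bounds, in each fiber, a compact domain strictly star-shaped with respect to the origin. Riemannian and Finsler geodesic flows are of this type. We shall use the following result.

\begin{thm}\label{reeb}
{\em (Macarini and Schlenk \cite{ms11})} Let $M$ be closed. Assume that for some field $\K$
\[
\liminf_{T\to+\infty}\frac1T\log\mathrm{rank}\bigl(H_*(\Omega^T;\K)\to H_*(\Omega;\K)\bigr)>0.
\]
Then every $C^\infty$ Reeb flow on the spherization of $T^*M$ has positive topological entropy.
\end{thm}

\section{Growth of the Pontrjagin algebra}\label{proofs}

\subsection{Two algebraic statements}

The first statement extracts what we need from the finite dimensionality of a manifold. It is proved in Appendix \ref{depthsec}.

\begin{prop}\label{depth}
Let $Y$ be a simply connected space and let $U=H_*(\Omega Y;\K)$.
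\begin{enumerate}
\item If $H_i(Y;\K)=0$ for all large $i$, then $\Tor^U(\K,U^\vee)\neq0$.
\item If every $U_j$ is finite dimensional, then so is every $H_i(Y;\K)$.
\end{enumerate}
\end{prop}

The second statement is the core of the paper. It is proved in Section \ref{hopf}.

\begin{thm}\label{main}
Let $U$ be a connected graded Hopf algebra over a field $\K$, such that $\Tor^U(\K,U^\vee)\neq 0$. Assume that one of the following conditions holds:
\begin{enumerate}
\item[(a)] $P_j(U)$ is infinite dimensional for some $j$;
\item[(b)] there is $\beta>0$ such that $\dim P_j(U)\geq e^{\beta j}$ for infinitely many $j$.
\end{enumerate}
Then $U$ contains a finitely generated Hopf subalgebra of exponential growth.
\end{thm}

\subsection{Proof of Theorem C}

Let $U=H_*(\Omega Y;\K)$. By the first part of Proposition \ref{depth}, it is enough to check (a) or (b).

Assume that $H_*(Y;\K)$ is infinite dimensional. Since it vanishes in high degrees, some $H_i(Y;\K)$ is infinite dimensional. By the second part of Proposition \ref{depth}, there is a least $j$ for which $U_j$ is infinite dimensional. The map $\overline\Delta$ sends $U_j$ into the finite dimensional space $\bigoplus_{0<i<j}U_i\otimes U_{j-i}$. So its kernel $P_j(U)$ is infinite dimensional, and (a) holds.

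In the remaining case $\K=\Q$, the space $H_*(Y;\Q)$ is finite dimensional, and $\pi_*(Y)\otimes\Q$ is not. The theorem of F\'elix, Halperin and Thomas (\cite{fht82}, or \cite[\S33]{fht01}) then provides $C>1$ such that
\[
\sum_{i\leq m}\dim\pi_i(Y)\otimes\Q\geq C^m\qquad\mbox{for all large } m.
\]
By the Cartan--Serre theorem, $P_j(U)\cong\pi_{j+1}(Y)\otimes\Q$. Hence (b) holds. \qed

\subsection{Proof of Theorems A and B}

Let $M$ satisfy the assumption of Theorem B. The homology of $\Mt$ vanishes above $\dim M$, so Theorem C applies to $Y=\Mt$ and to a suitable field. By Proposition \ref{level},
\begin{equation}\label{growth}
\dim U^T\geq e^{h_0T}\qquad\mbox{for all large } T.
\end{equation}
By Lemma \ref{morse}, Theorem B holds with any $h\in\,]0,h_0[$.

Now let $M$ be closed, and assume that one of the two conclusions of Theorem A fails. Then (\ref{growth}) holds for every Riemannian metric. In Lemma \ref{morse} we can choose $\omega_1$ and $\omega_2$ with $\ell\leq 2\,\mathrm{diam}\, M+1$. By Sard's theorem, almost every $y$ is non-conjugate to $x$. So (\ref{entropy}) gives $\htop\geq h_0>0$ for the geodesic flow. Furthermore, $U^T$ is contained in the image of $H_*(\Omega^T;\K)$. Hence Theorem \ref{reeb} shows that every Reeb flow on the spherization has positive entropy. This proves Theorem A. \qed

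\subsection{Further consequences}

\begin{cor}\label{euler}
Let $M$ be as in Theorem A. Then $\chi(M)\geq0$. If $\pi_1(M)$ is infinite, then all the $L^2$-Betti numbers of $\Mt$ vanish. In this case $\chi(M)=0$ and, if $M$ is oriented, its signature is zero.
\end{cor}

\begin{proof}
Set $\pi=\pi_1(M)$. If $\pi$ is finite, we use the fact that a rationally elliptic space has non-negative Euler characteristic \cite[\S32]{fht01}.

Let $\pi$ be infinite. Theorem \ref{reeb}, applied to homology in degree zero, shows that $\pi$ has subexponential growth. So $\pi$ is amenable. By a lemma of J.\ Cheeger and M.\ Gromov \cite[\S3]{cg86}, the space of harmonic $\ell^2$-cochains of $\Mt$, with respect to a triangulation lifted from $M$, injects into $H^*(\Mt;\R)$. By Theorem A it is a finite dimensional invariant subspace of a finite sum of copies of $\ell^2(\pi)$. Since $\pi$ is infinite, it is zero. The last assertion follows from Atiyah's $L^2$-index theorem \cite{ati76}.
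\end{proof}

\begin{rem}\em
Over $\Q$, the result determines exactly which closed manifolds satisfy the assumption of Theorem \ref{reeb}: those for which $\pi_1(M)$ has exponential growth or $\Mt$ is not rationally elliptic. Indeed, $\Omega^T$ meets only the components of $\Omega$ which contain a loop of length at most $T$. By the approximation with broken geodesics \cite[\S16]{mil63}, the image of its homology lies in degrees $O(T^2)$. Finally, if $\Mt$ is elliptic, the Betti numbers of each component of $\Omega$ grow at most polynomially with the degree.
\end{rem}

\section{Hopf algebras of finite depth}\label{hopf}

In this section we prove Theorem \ref{main}. We use the bar complex $B(G;W)$, which computes $\Tor^G(\K,W)$, and the operators $\theta_x$ on it. Both are described in Appendix \ref{barsec}.

\subsection{The fixed data}

Let $U$ be as in Theorem \ref{main}, and set $\mathcal O:=U^\vee$. Fix $p\geq0$ and a homogeneous cycle
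\[
z\in B_p(U;\mathcal O)=\overline U^{\otimes p}\otimes\mathcal O
\]
which is not a boundary. Choose non-zero finite dimensional graded subspaces $S\subset\overline U$ and $F\subset\mathcal O$ such that
\[
z\in S^{\otimes p}\otimes F,\qquad \overline\Delta S\subset S\otimes S.
\]
The second condition can be achieved because $\overline\Delta$ lowers the degree of both factors, so we may add the factors of the coproducts repeatedly and stop after finitely many steps. Let $E$ be the subalgebra generated by $S$. It is a Hopf subalgebra of $U$.

Let $\sigma\geq1$ and $b\geq0$ be integers such that $S$ lies in degrees at most $\sigma$ and $F$ lies in degrees at least $-b$. Set
\begin{equation}\label{R}
R:=b+p\sigma+1.
\end{equation}
These data will not change.

A finite dimensional subspace $X\subset P_j(U)$, $j\geq1$, is called {\em admissible} if
\[
X\cap E=(0)\qquad\mbox{and}\qquad\dim X\geq R.
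\]
We denote by $G(X)$ the subalgebra generated by $E$ and $X$. It is a finitely generated Hopf subalgebra of $U$.

\subsection{Independence of iterated commutators}

We begin with a familiar fact of Poincar\'e--Birkhoff--Witt type, which holds in every characteristic (compare \cite{fs14}).

\begin{lem}\label{pbw}
Let $x_1,\dots,x_N$ be linearly independent primitive elements of degree $j$ in a connected graded Hopf algebra $Q$. Then the products
\[
x_I:=x_{i_1}\cdots x_{i_R},\qquad I=\{i_1<\dots<i_R\}\subset\{1,\dots,N\},
\]
are linearly independent.
\end{lem}

\begin{proof}
Apply the iterated coproduct $Q\to Q^{\otimes R}$ and take the component in $Q_j^{\otimes R}$. The image of $x_I$ is the sum, with signs, of the $R!$ tensors obtained by permuting the factors of $x_{i_1}\otimes\dots\otimes x_{i_R}$. As $I$ and the permutation vary, these tensors are linearly independent.
\end{proof}

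\begin{prop}\label{indep}
Let $X\subset P_j(U)$ be admissible, with basis $x_1,\dots,x_N$. Then the $\binom NR$ chains
\[
z_I:=\theta_{x_{i_R}}\cdots\theta_{x_{i_1}}z\in B_p(U;\mathcal O),\qquad I=\{i_1<\dots<i_R\},
\]
are linearly independent.
\end{prop}

\begin{proof}
Write $G=G(X)$. Let $J$ be the two-sided ideal of $G$ generated by $\overline E$. It is a Hopf ideal, so the projection
\[
\rho:G\to Q:=G/J
\]
is a morphism of connected Hopf algebras. Since $G$ and $E$ agree in degrees less than $j$, we have $J_j=E_j$. So $\rho$ is injective on $X$, and by Lemma \ref{pbw} the elements $\rho(x_I)$ are linearly independent.

Consider the subalgebra
\[
K:=\{a\in G\mid(\mathrm{id}\otimes\rho)\Delta a=a\otimes1\}.
\]
It contains $E$. It is stable under $[x,\cdot\,]$ for every $x\in X$, because for $a\in K$
\[
(\mathrm{id}\otimes\rho)\Delta[x,a]=[x\otimes1+1\otimes\rho(x),\,a\otimes1]=[x,a]\otimes1.
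\]
Therefore the subcomplex $B(K;\mathcal O)$ contains $z$ and is stable under $\theta_x$. In particular, $\theta_x$ sends cycles of this subcomplex to cycles of this subcomplex.

Let $G$ act on $Q^\vee$ through $\rho$, and on $\mathcal O\otimes Q^\vee$ through the coproduct. By the definition of $K$,
\[
a(f\otimes\varphi)=af\otimes\varphi,\qquad\forall a\in K,\ f\in\mathcal O,\ \varphi\in Q^\vee.
\]
Hence, if $w$ is a homogeneous cycle in $B_p(K;\mathcal O)$ and $\varphi\in Q^\vee$, then $w\otimes\varphi$ is a cycle in $B_p(G;\mathcal O\otimes Q^\vee)$. Since $x\in X$ is primitive,
\[
\theta_x(w\otimes\varphi)=\theta_xw\otimes\varphi+(-1)^{j|w|}\,w\otimes x\varphi.
\]
The left-hand side is a boundary, by (\ref{cartan}). So $\theta_xw\otimes\varphi$ is homologous to $\pm\,w\otimes x\varphi$, with a sign which depends only on $j$ and on the degree of $w$. Using this fact $R$ times, we obtain
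\begin{equation}\label{move}
[z_I\otimes\varphi]=\pm\,[z\otimes x_I\varphi]\qquad\mbox{in }\Tor^G_p(\K,\mathcal O\otimes Q^\vee),
\end{equation}
with a sign which does not depend on $I$.

Assume by contradiction that $\sum_I\lambda_Iz_I=0$, with coefficients which are not all zero. The element $u:=\sum_I\lambda_Ix_I$ has a non-zero image in $Q_{Rj}$. Choose $\varphi\in\Hom(Q_{Rj},\K)$ which does not vanish on $\rho(u)$. Then $u\varphi$ is a non-zero multiple of the counit $\varepsilon\in(Q^\vee)_0$. By (\ref{move}), the cycle $z\otimes\varepsilon$ is a boundary in $B(G;\mathcal O\otimes Q^\vee)$.

By \cite[Theorem 4.4]{mm65}, a connected graded Hopf algebra over a field is free over each of its Hopf subalgebras, on either side. Thus the functor
\[
W\mapsto\Hom_G(W,\mathcal O)\cong(U\otimes_GW)^\vee
\]
is exact, that is, $\mathcal O$ is an injective graded $G$-module. Consequently the injective $G$-linear map
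\[
\mathcal O\to\mathcal O\otimes Q^\vee,\qquad f\mapsto f\otimes\varepsilon,
\]
has a $G$-linear left inverse. Applying it, we see that $z$ is a boundary in $B(G;\mathcal O)$, hence in $B(U;\mathcal O)$. This contradicts the choice of $z$.
\end{proof}

\subsection{New primitive elements}

In the next statement it is essential that $c$ does not depend on $X$ or on $j$.

\begin{prop}\label{step}
There is a number $c\in\,]0,1]$ with the following property. For every admissible subspace $X\subset P_j(U)$ there are integers $2\leq r\leq R$ and $1\leq d\leq\sigma$ such that
\[
\dim P_{rj+d}(G(X))\geq c\,(\dim X)^r.
\]
\end{prop}

\begin{proof}
Set $N=\dim X$, $s=\dim S$, $G=G(X)$, and
\[
\tau:=\max\bigl\{N^{-r}\dim P_{rj+d}(G)\ \big|\ 2\leq r\leq R,\ 1\leq d\leq\sigma\bigr\},
\]
with $\tau=0$ if this set is empty. We must bound $\tau$ from below. For $r\geq0$, let $D_r^d\subset G_{rj+d}$ be the span of the elements
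\[
[y_1,[y_2,\dots[y_r,a]\dots]],\qquad y_1,\dots,y_r\in X,\ a\in S_d,
\]
and let $D_r=\sum_dD_r^d$. Clearly,
\begin{equation}\label{trivial}
\dim D_r\leq sN^r.
\end{equation}

We claim that there are numbers $C_1\leq\dots\leq C_\sigma$, depending only on the fixed data, such that
\begin{equation}\label{claim}
\dim D_r^d\leq C_d\,\tau N^r\qquad\mbox{whenever } 1\leq d\leq\sigma \mbox{ and } d<r\leq R.
\end{equation}
If $y$ is primitive, then $\overline\Delta[y,a]=[y\otimes1+1\otimes y,\overline\Delta a]$. Together with $\overline\Delta S\subset S\otimes S$, this implies that
\[
\overline\Delta D_r^d\subset\sum D_{r'}^{d'}\otimes D_{r''}^{d''},
\]
where the sum is over $r'+r''=r$ and $d'+d''=d$, with $r',r''\geq 0$ and $d',d''\geq1$. The kernel of $\overline\Delta$ on $D_r^d$ lies in $P_{rj+d}(G)$. Since $r>d\geq1$, we get
\[
\dim D_r^d\leq\tau N^r+\sum\dim D_{r'}^{d'}\cdot\dim D_{r''}^{d''}.
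\]
We argue by induction on $d$. For $d=1$ the sum is empty, and we take $C_1=1$. For $d>1$, the inequality $r>d$ implies that in each term $r'>d'$ or $r''>d''$. We estimate the corresponding factor by the inductive assumption, and the other one by (\ref{trivial}). This proves (\ref{claim}) with $C_d=1+(R+1)\,\sigma s\,C_{d-1}$.

By formula (\ref{theta}), all the chains $z_I$ of Proposition \ref{indep} belong to
\begin{equation}\label{where}
\sum_{r_0+r_1+\dots+r_p=R}D_{r_1}\otimes\dots\otimes D_{r_p}\otimes X^{r_0}F.
\end{equation}
The module $\mathcal O$ vanishes in positive degrees, so $X^{r_0}F=0$ for $r_0>b$. If $r_0\leq b$, then (\ref{R}) gives $r_1+\dots+r_p>p\sigma$, so $r_i>\sigma$ for some $i\geq1$. For this index, (\ref{claim}) gives $\dim D_{r_i}\leq\sigma C_\sigma\tau N^{r_i}$. We estimate the other factors by (\ref{trivial}) and by $\dim X^{r_0}F\leq N^{r_0}\dim F$. The sum (\ref{where}) has at most $(R+1)^p$ terms. Since $N\geq R$, Proposition \ref{indep} yields
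\[
\Bigl(\frac NR\Bigr)^R\leq\binom NR\leq(R+1)^p\,s^p\,\sigma C_\sigma\,(\dim F)\,\tau N^R.
\]
Thus $\tau$ is bounded from below by a positive number which depends only on the fixed data. (If $p=0$, the space (\ref{where}) is zero, and the argument shows that there are no admissible subspaces.)
\end{proof}

\subsection{The iteration}

Set $\kappa:=c/2$. Given $\alpha>0$, we say that an admissible subspace $X\subset P_j(U)$ is {\em $\alpha$-large} if
\begin{equation}\label{large}
\kappa\dim X\geq e^{\alpha(j+\sigma)}\qquad\mbox{and}\qquad\dim E_i\leq e^{\alpha i}\quad\forall i\geq j.
\end{equation}

\begin{lem}\label{iterate}
If $X$ is $\alpha$-large, then $G(X)$ has exponential growth.
\end{lem}

\begin{proof}
Let $X\subset P_j(U)$ and $N=\dim X$. Take $r$ and $d$ from Proposition \ref{step}, and set $j'=rj+d>j$. Since $r\geq2$, $\kappa\leq1$ and $d\leq\sigma$,
\begin{equation}\label{power}
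\kappa^2N^r\geq(\kappa N)^r\geq e^{\alpha(rj+2\sigma)}\geq e^{\alpha(j'+\sigma)}.
\end{equation}
In particular, $\dim E_{j'}\leq e^{\alpha j'}\leq\kappa N^r$. The finite dimensional space $P_{j'}(G(X))$ has dimension at least $2\kappa N^r$. So it contains a subspace $X'$ with
\[
X'\cap E=(0),\qquad\dim X'\geq\kappa N^r.
\]
Since $\kappa N\geq1$, we have $\dim X'\geq N\geq R$, so $X'$ is admissible. By (\ref{power}), it is $\alpha$-large. Moreover, $G(X')\subset G(X)$.

Repeating this construction, we find $\alpha$-large subspaces of $G(X)$ in arbitrarily high degrees. Hence $\dim G(X)_i\geq e^{\alpha i}$ for infinitely many $i$, and Lemma \ref{fekete} applies.
\end{proof}

We can now prove Theorem \ref{main}.

Assume (a), and let $P_j(U)$ be infinite dimensional. Since $E$ is finitely generated by elements of positive degree, there is $\alpha>0$ such that $\dim E_i\leq e^{\alpha i}$ for every $i$. As $E_j$ is finite dimensional, $P_j(U)$ contains admissible subspaces of arbitrarily large dimension. One of them is $\alpha$-large, and Lemma \ref{iterate} gives the conclusion.

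Assume (b), and set $\alpha=\beta/2$. If $\dim E_i>e^{\alpha i}$ for infinitely many $i$, then $E$ itself has exponential growth, by Lemma \ref{fekete}. Otherwise, the second condition in (\ref{large}) holds for all large $j$. For infinitely many $j$, the space $P_j(U)$ then has a finite dimensional subspace of dimension at least $e^{2\alpha j}-e^{\alpha j}$ which meets $E$ trivially. For $j$ large this subspace is admissible and $\alpha$-large, and we conclude again by Lemma \ref{iterate}. \qed

\appendix

\section{Appendix -- Bar constructions}\label{appendix}

\subsection{The bar complex and inner derivations}\label{barsec}

Let $G$ be an augmented graded algebra with augmentation ideal $\overline G$, and let $W$ be a graded left $G$-module. The bar complex $B(G;W)$ is the direct sum of the spaces $B_p(G;W)=\overline G^{\otimes p}\otimes W$. Its elements are written as $[a_1|\dots|a_p]f$. Setting
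\[
\epsilon_i:=\sum_{l\leq i}(|a_l|+1),
\]
such an element has total degree $\epsilon_p+|f|$, and its boundary is
\[
\partial[a_1|\dots|a_p]f=\sum_{i=1}^{p-1}(-1)^{\epsilon_i}[a_1|\dots|a_ia_{i+1}|\dots|a_p]f-(-1)^{\epsilon_{p-1}}[a_1|\dots|a_{p-1}]a_pf.
\]
The homology of this complex is $\Tor^G(\K,W)$. For a homogeneous $x\in\overline G$, define
\begin{equation}\label{theta}
\begin{split}
\theta_x[a_1|\dots|a_p]f:=&\sum_{i=1}^p(-1)^{|x|(\epsilon_{i-1}+1)}[a_1|\dots|\,[x,a_i]\,|\dots|a_p]f\\
&+(-1)^{|x|\epsilon_p}[a_1|\dots|a_p]\,xf,
\end{split}
\end{equation}
and
\[
\eta_x[a_1|\dots|a_p]f:=\sum_{i=0}^p(-1)^{(|x|+1)\epsilon_i}[a_1|\dots|a_i|x|a_{i+1}|\dots|a_p]f.
\]
Then
\begin{equation}\label{cartan}
\partial\eta_x+(-1)^{|x|}\eta_x\partial=-\theta_x.
\end{equation}
Indeed, on the left-hand side the terms in which $x$ is not multiplied by a neighbor cancel in pairs. The remaining terms contain $xa_i$, $a_ix$ or $xf$, and they add up to $-\theta_x$. In particular, $\theta_x$ sends cycles to boundaries.

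\subsection{Proof of Proposition \ref{depth}}\label{depthsec}

Let $\mathcal C$ be the differential graded algebra of singular chains on the space of Moore loops of $Y$, with coefficients in $\K$. Its homology is $U$, and $U_0=\K$. If $W$ is a differential graded left $\mathcal C$-module, we form $B(\mathcal C;W)$ by adding the internal differentials to $\partial$. We use three standard facts, see \cite{fht95}.

First, the functor $B(\mathcal C;\cdot)$ is exact, commutes with increasing unions, and preserves quasi-isomorphisms. Second, by a theorem of J.\ C.\ Moore,
\[
H_*(B(\mathcal C;\K))\cong H_*(Y;\K).
\]
Third, the filtration by the number of bars is exhaustive and bounded from below, so it gives a convergent spectral sequence
\begin{equation}\label{spectral}
E^1=B(U;H_*(W)),\qquad E^2=\Tor^U(\K,H_*(W))\ \Longrightarrow\ H_*(B(\mathcal C;W)).
\end{equation}

If every $U_j$ is finite dimensional, then $B(U;\K)$ is finite dimensional in each total degree. So (\ref{spectral}), with $W=\K$, proves the second assertion of Proposition \ref{depth}.

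For the first assertion, let $m$ be the largest degree such that $H_m(Y;\K)\neq0$. Let $W=\mathcal C^\vee$, whose homology is the $U$-module $U^\vee$. For $i\geq0$, let $W^{(i)}\subset W$ consist of all elements of degree greater than $-i$ and of the cycles of degree $-i$. Since $\mathcal C$ is non-negatively graded, these are differential submodules. Their union is $W$, and $W^{(0)}=\K$.

For $i\geq1$, the quotient $W^{(i)}/W^{(i-1)}$ maps quasi-isomorphically onto its homology. The latter is $\Hom(U_i,\K)$, placed in degree $-i$, and $\mathcal C$ acts on it through $U_0=\K$. Therefore
\[
H_{m+1}\bigl(B(\mathcal C;W^{(i)}/W^{(i-1)})\bigr)\cong H_{m+1+i}(Y;\K)\otimes\Hom(U_i,\K)=0.
\]
By the long exact sequence, each map
\[
H_m(B(\mathcal C;W^{(i-1)}))\to H_m(B(\mathcal C;W^{(i)}))
\]
is injective. Passing to the union, we find that $H_m(Y;\K)$ injects into $H_m(B(\mathcal C;W))$. So the latter group is not zero, and (\ref{spectral}) implies that $\Tor^U(\K,U^\vee)\neq0$. \qed

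\end{document}
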